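\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newenvironment{pf}[1][Proof]{\medskip\noindent\textbf{#1:} }{\hfill$\Box$\medskip}

\title{De Giorgi type results for elliptic systems\\ without variational structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study cooperative bistable systems $\Delta u=F(u)$ in $\R^N$, where $u:\R^N\to\R^m$ and $F$ need not be a gradient. We prove that, for $N\le 8$, a solution which is monotone in one direction and tends to the two stable states along that direction is a planar front. This is Savin's theorem, in the optimal range of dimensions, for systems that have no energy. It applies in particular to the Lotka--Volterra system with strong competition. The main tool is a comparison principle between solutions and sets of prescribed mean curvature. It shows that the blow-down limits of a solution minimize perimeter, in every dimension, although there is no functional for the solution itself to minimize.
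\end{abstract}

\section{Introduction}

Our starting point is a question that De Giorgi raised in 1978.

\begin{conj}
If $N\le 8$, a bounded entire solution of $\Delta u=u^3-u$ in $\R^N$ with $\partial_Nu>0$ depends on only one linear coordinate.
\end{conj}

The case $N=2$ is due to Ghoussoub and Gui \cite{GG} and the case $N=3$ to Ambrosio and Cabr\'e \cite{AC}. Savin \cite{Sa} reached $N\le8$ for solutions that tend to $\pm1$ as $x_N\to\pm\infty$, and Wang \cite{Wa} gave a second proof. The examples of del Pino, Kowalczyk and Wei \cite{DKW} show that Savin's theorem fails for $N\ge9$. In 2026, the hypothesis on the limits was removed for $N=4$ in \cite{CFFFS,LLWWWW}, and a proof for $N\le8$ was given in the preprint \cite{OA}.

Fazly and Ghoussoub \cite{FG} brought the problem to gradient systems $\Delta u=\nabla H(u)$. They identified the sign condition on the coupling that makes it meaningful, called orientability, treated $N\le3$, and conjectured that monotone solutions are one-dimensional up to $N=8$.

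All of these arguments use the energy. The Liouville theorem of \cite{FG} needs the symmetry of $D^2H$. Savin's proof needs minimality for the density estimates, for the convergence to a minimal surface, and for the Harnack inequality. Many basic orientable systems have no such energy. The standard example is the Lotka--Volterra system
\begin{equation}\label{LV}
\Delta U+U(1-U-k_1V)=0,\qquad d\,\Delta V+rV(1-V-k_2U)=0,
\end{equation}
with $d,r>0$ and $k_1,k_2>1$. Its interfaces formally move by mean curvature when the two species are balanced \cite{EY}, so one expects the same critical dimension. As far as we know, the analogue of Savin's theorem for \eqref{LV} has been open even for $N=2$.

We show that the energy is not needed. Consider
\begin{equation}\label{main}
\Delta u=F(u)\quad\text{in }\R^N,\qquad u:\R^N\to\R^m,\quad F\in C^2(\R^m;\R^m),\quad N\ge2.
\end{equation}
Unequal diffusion coefficients are absorbed in $F$. Inequalities between vectors are meant componentwise, and $[p,q]=\{w:p\le w\le q\}$.

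\begin{dfn}\label{bist}
Let $p<q$ be zeros of $F$. We call \eqref{main} \emph{cooperative and bistable} on $[p,q]$ if the following hold.
\begin{enumerate}
\item[(A1)] $\partial_jF_i\le0$ in $[p,q]$ whenever $i\ne j$.
\item[(A2)] The eigenvalues of $DF(p)$ and $DF(q)$ have positive real part.
\item[(A3)] There is a monotone travelling front: for some $c\in\R$ and $b_1,\dots,b_m>0$, there is a nondecreasing $g:\R\to\R^m$ with
\[
g_i''+cb_ig_i'=F_i(g)\quad(1\le i\le m),\qquad g(-\infty)=p,\quad g(+\infty)=q .
\]
\item[(A4)] For every splitting of $\{1,\dots,m\}$ into nonempty sets $I$ and $J$, there are $i\in I$, $j\in J$ and $t\in\R$ with $\partial_jF_i(g(t))<0$.
\end{enumerate}
\end{dfn}

After changing the signs of some components, (A1) is the orientability condition of \cite{FG}, now without symmetry. Condition (A4) excludes decoupled systems, whose components can be fronts in different directions. Condition (A3) is necessary for the conclusion below. It follows from (A1) and (A2) if $F$ has finitely many other zeros in $[p,q]$, at each of which $DF$ is irreducible and has an eigenvalue with negative real part \cite[Chapter 3]{VVV}.

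When $c=0$, a \emph{planar front} is a function $g(e\cdot x+t_0)$ with $|e|=1$ and $t_0\in\R$. Here is our main result.

\begin{thm}\label{T1}
Let \eqref{main} be cooperative and bistable on $[p,q]$, and let $N\le8$. If $u$ is a solution with $\partial_Nu\ge0$ and
\begin{equation}\label{lim}
\lim_{x_N\to-\infty}u(x',x_N)=p,\qquad \lim_{x_N\to+\infty}u(x',x_N)=q\qquad\text{for each }x'\in\R^{N-1},
\end{equation}
then $c=0$ and $u$ is a planar front.
\end{thm}

The limits in \eqref{lim} are only pointwise. The bound on $N$ is optimal by \cite{DKW}, already for $m=1$.

\begin{cor}\label{CLV}
Let $N\le8$, $d,r>0$ and $k_1,k_2>1$. Let $(U,V)$ solve \eqref{LV} in $\R^N$ with $\partial_NU\ge0\ge\partial_NV$. If $(U,V)$ tends pointwise to $(0,1)$ as $x_N\to-\infty$ and to $(1,0)$ as $x_N\to+\infty$, then $U$ and $V$ are functions of the same linear coordinate.
\end{cor}

The following notion will take the place of energy minimality. For the scalar equation it implies minimality, by the calibration argument of \cite{AAC}.

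\begin{dfn}
A solution $u$ is \emph{embedded} if $u=u^0$ for a family $(u^s)_{s\in\R}$ of entire solutions with values in $[p,q]$ which is continuous in $(s,x)$, is nondecreasing in $s$, and tends locally uniformly to $p$ as $s\to-\infty$ and to $q$ as $s\to+\infty$.
\end{dfn}

The solution in Theorem \ref{T1} is embedded in the family $u(\cdot+se_N)$. Theorem \ref{T1} is therefore contained in the next statement.

\begin{thm}\label{T2}
Let \eqref{main} be cooperative and bistable on $[p,q]$, and let $u$ be an embedded solution other than $p$ and $q$. Then $c=0$, and $u$ is a planar front in each of the following cases:
\begin{enumerate}
\item[(i)] $N\le7$;
\item[(ii)] $N=8$ and $\partial_Nu\ge0$;
\item[(iii)] $N$ is arbitrary, $\partial_Nu\ge0$, \eqref{lim} holds, and some level set $\{u_1=\mu\}$ with $p_1<\mu<q_1$ lies in a region $\{|x_N|\le C(1+|x'|)\}$.
\end{enumerate}
\end{thm}

The central step is Theorem \ref{T3}: in every dimension, the blow-down limits of an embedded solution minimize perimeter. Without an energy bound, one has to exclude that the two phases mix on a set of positive volume. We do this by minimizing the perimeter with a weak volume force that acts wherever $u$ is not close to $p$. The minimizer supports a barrier, and the strong maximum principle prevents contact exactly where the force acts. Once mixing is excluded, we improve flatness by trapping the interface between two graphs of constant mean curvature. No Harnack inequality for level sets is needed.

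The closest nonvariational results that we know concern one fully nonlinear equation. De Silva and Savin \cite{DS} treat the plane, and Savin \cite{Sa2} treats level sets that are assumed to be Lipschitz, flat, or bounded on one side by a hyperplane. Rigidity of systems under \emph{uniform} limits is studied in \cite{FSS}. We use several known ideas. Barriers made of a perturbed front and a distance function go back to \cite{FM,BSS}. The scheme of blow-down followed by improvement of flatness is Savin's \cite{Sa}; see also \cite{DSV}. The final sliding argument follows \cite{BBG,BHM}.

\section{A comparison principle for systems and a first application}

We assume (A1)--(A4) throughout. A \emph{solution} is an entire solution of \eqref{main} with values in $[p,q]$. Solutions are uniformly bounded in $C^{2,\alpha}$, so every sequence of them has a subsequence converging in $C^2_{loc}$. The substitution
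\[
(u,\ p,\ q,\ F(w),\ g(t),\ c)\ \longmapsto\ (-u,\ -q,\ -p,\ -F(-w),\ -g(-t),\ -c)
\]
preserves the hypotheses and the property of being embedded. Each statement below thus has a \emph{mirror} version in which $p$ and $q$ are exchanged. A scalar added to a vector is added to each component.

By (A1) and (A2), $DF(p)$ and $DF(q)$ are nonsingular $M$-matrices. Hence there are vectors $\varphi^\pm\ge1$ and numbers $a,\delta>0$ such that $p+\delta\varphi^-<q-\delta\varphi^+$ and
\begin{equation}\label{stab}
DF\,\varphi^-\ge a\varphi^-\ \text{ in }\cP:=[p,p+\delta\varphi^-],\qquad
DF\,\varphi^+\ge a\varphi^+\ \text{ in }\cQ:=[q-\delta\varphi^+,q].
\end{equation}
The number $\delta$ can be taken as small as we wish. By (A1), for $w,\tilde w\in[p,q]$,
\begin{equation}\label{qm}
w\ge\tilde w\ \text{ and }\ w_i=\tilde w_i\quad\Longrightarrow\quad F_i(w)\le F_i(\tilde w).
\end{equation}
Differentiating (A3) and using the strong maximum principle gives $g'>0$.

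\begin{lemma}\label{basic}
Let $w$ and $\tilde w$ be solutions. There are constants $C,\kappa>0$, independent of them, for which the following hold.
\begin{enumerate}
\item[(i)] If $w\ge\tilde w$ and $w_i=\tilde w_i$ at one point, then $w_i\equiv\tilde w_i$. If in addition $c=0$ and $\tilde w$ is a planar front, then $w\equiv\tilde w$.
\item[(ii)] If $\tilde w(B_r(x))\subset\cQ$, then $|q-\tilde w(x)|\le Ce^{-\kappa r}$. Also $|q-g|+|g'|+|g''|\le Ce^{-\kappa t}$ for $t\ge0$.
\item[(iii)] If $w\le\tilde w$ at every point where both $w\notin\cP$ and $\tilde w\notin\cQ$, then $w\le\tilde w$ in $\R^N$.
\end{enumerate}
\end{lemma}

\begin{pf}
(i) By \eqref{qm}, $\Delta(w_i-\tilde w_i)\le C(w_i-\tilde w_i)$, and the strong maximum principle gives the first claim. For the second, let $I$ be the set of indices with $w_i\equiv\tilde w_i$, and suppose that its complement $J$ is nonempty. Then $w_j>\tilde w_j$ everywhere for $j\in J$. Take $i,j,t$ from (A4). At a point where $\tilde w=g(t)$ we get $F_i(w)<F_i(\tilde w)$, which contradicts $w_i\equiv\tilde w_i$.

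(ii) Put $z=\max_i(w_i-\tilde w_i)/\varphi_i^+$. Consider a point where $\tilde w\in\cQ$ and $z>0$, and let $i$ attain the maximum there. The vector $\hat w=\max(w,\tilde w)$ lies in $\cQ$, and $0\le\hat w-\tilde w\le z\varphi^+$ with equality in the $i$-th component on the right. By \eqref{qm}, (A1) and \eqref{stab},
\[
\Delta(w_i-\tilde w_i)\ge F_i(\hat w)-F_i(\tilde w)\ge az\varphi_i^+ .
\]
Therefore $z/Z$ has no local maximum at such a point, where $Z(y)=\sum_l\cosh\big(\sqrt{a/2}\,(y-x)_l\big)$. Taking $w\equiv q$ gives the first estimate. The same computation for $g$, with $Z=e^{-\kappa t}+\eps e^{\kappa t}$, $\kappa$ small and $\eps\to0$, gives the decay of $q-g$. The equation then gives the decay of $g'$ and $g''$.

(iii) Let $O$ be the open set where $w\le\tilde w$ fails. It is covered by the closed sets $\{w\in\cP\}$ and $\{\tilde w\in\cQ\}$, which do not meet in $O$. So $O^+=O\cap\{\tilde w\in\cQ\}$ is open, and $z$ is bounded and positive in $O^+$ and vanishes on $\partial O^+$. If $O^+$ were nonempty, $z/Z$ would have a positive maximum in it, which we have just excluded. The mirror argument disposes of $O\setminus O^+$.
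\end{pf}

We now truncate the front. Fix a smooth $\varphi:\R\to[1,\infty)^m$ equal to $\varphi^-$ for $t\le-1$ and to $\varphi^+$ for $t\ge1$. Fix also a smooth $\zeta:\R\to[0,1]$ equal to $1$ for $t\le0$ and to $0$ for $t\ge1$. For small $\eta>0$, set
\[
M=\frac3\kappa|\log\eta|,\qquad G(t)=p+\int_{-\infty}^tg'(s)\zeta(s-M)\,ds-\eta\varphi(t).
\]
By Lemma \ref{basic}(ii) and its mirror, $G=g-\eta\varphi+O(\eta^2)$ in $C^2(\R)$. For small $\eta$ we also have:
\begin{itemize}
\item $G\le q-\eta$ and $G'\ge0$ on $\R$, and $G'\le g'$ for $|t|\ge1$;
\item $G<p$ on $(-\infty,-M]$, and $G$ is a constant belonging to $\cQ$ on $[M+1,\infty)$.
\end{itemize}

\begin{lemma}\label{profile}
There is $\Lambda>0$ such that the following holds for all small $\eta$. If $w\in[p,q]$, $w\ge G(t)$ and $w_i=G_i(t)$, then
\[
G_i''(t)+(\Lambda\eta+cb_i)G_i'(t)-F_i(w)\ge a\eta/2 .
\]
\end{lemma}

\begin{pf}
Let $\hat G=\max(G(t),p)$. This vector lies in $[p,q]$, satisfies $0\le\hat G-G(t)\le C\eta$, and has $i$-th component $w_i$. Using \eqref{qm}, then (A1) at $\hat G$ and Taylor's formula, we get
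\[
F_i(w)\le F_i(\hat G)\le F_i(G)+C\eta^2\le F_i(g)-\eta\,(DF(g)\varphi)_i+C\eta^2 .
\]
Together with (A3), this gives
\[
G_i''+cb_iG_i'-F_i(w)\ge\eta\big[(DF(g)\varphi)_i-\varphi_i''-cb_i\varphi_i'\big]-C\eta^2 .
\]
By \eqref{stab}, the bracket is at least $a$ outside a fixed interval $[-T,T]$. On that interval the bracket is bounded and $G_i'$ has a positive lower bound independent of $\eta$. Since $G_i'\ge0$ everywhere, a large $\Lambda$ gives the claim.
\end{pf}

From now on, $u$ is an embedded solution other than $p$ and $q$. We define its phases and its interface by
\[
P=\{x:u(x)\in\cP\},\qquad Q=\{x:u(x)\in\cQ\},\qquad \Gamma=\R^N\setminus(P\cup Q).
\]
The sets $P$ and $Q$ are closed and disjoint, so a connected set that avoids $\Gamma$ lies in one of them. By Lemma \ref{basic}(ii) and its mirror, $\Gamma\ne\emptyset$.

\begin{lemma}\label{contact}
Let $\eta$ be small, and let $t:\R^N\to\R$ be continuous with $t(x)\to-\infty$ as $|x|\to\infty$. Suppose that $G(t)\le u$ fails somewhere. Then there are a solution $\tilde u$, a point $x$ and an index $i$ such that
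\[
\tilde u\ge u\ \text{ and }\ \tilde u\ge G(t)\ \text{ in }\R^N,\qquad \tilde u_i(x)=G_i(t(x)),\qquad -M<t(x)\le M+1 .
\]
Moreover, if $\tau$ is a $C^2$ function with $\tau\le t$ near $x$, $\tau(x)=t(x)$ and $|\nabla\tau(x)|=1$, then
\begin{equation}\label{key}
G_i'(t(x))\,\big(\Lambda\eta+cb_i-\Delta\tau(x)\big)\ge a\eta/2 .
\end{equation}
\end{lemma}

\begin{pf}
We have $G(t)\le q-\eta$ everywhere, and $G(t)<p$ on $\{t\le-M\}$, whose complement is bounded. So $u^s\ge G(t)$ for large $s$. The least such $s$ is positive, and $\tilde u=u^s$ touches $G(t)$ in some component $i$ at a point $x$ with $t(x)>-M$.

If $t(x)>M+1$, then $G(t)$ is constant near $x$. This gives $F_i(\tilde u(x))=\Delta\tilde u_i(x)\ge0$, contrary to Lemma \ref{profile}. Finally, $\tilde u_i-G_i(\tau)$ has a local minimum at $x$ because $G'\ge0$. Hence $F_i(\tilde u(x))\ge G_i''+G_i'\Delta\tau(x)$, and Lemma \ref{profile} gives \eqref{key}.
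\end{pf}

As a first application, the front must be stationary.

\begin{cor}\label{czero}
The speed $c$ is zero.
\end{cor}

\begin{pf}
Suppose that $c<0$. Fix $x_0$ and take $t=\tau=R-|x-x_0|$. Where $t\le M+1$, we have $\Delta t\ge-(N-1)/(R-M-1)$. So \eqref{key} is impossible when $\eta$ is small and $R$ is large. Lemma \ref{contact} gives $u(x_0)\ge G(M+1)\ge q-C\eta$, and hence $u\equiv q$, a contradiction. The mirror argument excludes $c>0$.
\end{pf}

We write $\cH_E$ for the mean curvature of $\partial E$, namely the tangential divergence of the outer normal. It is positive for a ball. The next comparison principle requires no bound on the principal curvatures.

\begin{prop}\label{comp}
Let $\eta$ be small and let $E\subset\R^N$ be compact. Suppose that every $y\in\partial E$ at which $E$ has an exterior tangent ball satisfies one of the following:
\begin{enumerate}
\item[(a)] $B_{5M}(y)\subset Q$;
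\item[(b)] near $y$, the set $E$ is the closure of a $C^2$ domain, and $\cH_E(y)\le-\Lambda\eta$.
\end{enumerate}
Then $E\subset Q$.
\end{prop}

\begin{pf}
We may assume that $E\neq\emptyset$. Take $t=M+2-\dist(\cdot,E)$. Since $G(t)\in\cQ$ on $E$, it is enough to show that $G(t)\le u$. If this fails, Lemma \ref{contact} gives a contact point $x$ with $1\le\rho:=\dist(x,E)<2M+2$. Let $y$ be a nearest point of $E$, and write $x=y+\rho e$.

In case (a) we have $B_{2M}(x)\subset Q$. Lemma \ref{basic}(ii) gives $\tilde u(x)\ge u(x)>q-\eta\ge G(t(x))$, so there is no contact at $x$.

In case (b), let $d$ be the signed distance to $\partial E$, positive outside $E$. It is $C^2$ near $y$, and $\Delta d(y)=\cH_E(y)$. For $z$ near $y$ we have
\[
\dist(z+\rho e,E)\le\rho+d(z).
\]
For $d(z)\ge0$ this is the triangle inequality, and for $d(z)<0$ it holds because $B_{|d(z)|}(z)\subset E$. Thus $\tau=M+2-\rho-d(\cdot-\rho e)$ touches $t$ from below at $x$. Since $\Delta\tau(x)=-\cH_E(y)\ge\Lambda\eta$, this contradicts \eqref{key}.
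\end{pf}

\section{Blow-down limits minimize perimeter}

We shall use the following standard facts on sets of finite perimeter; see \cite[Chapters 21, 26 and 27]{Ma} and \cite[Chapter 15]{Gi}. Let $h$ be a bounded Lipschitz function that equals a negative constant outside a ball $B$. The functional
\[
J_h(E)=\Per(E)-\int_Eh
\]
has a minimizer among bounded sets. Intersecting with $B$ does not increase $J_h$, so we may take the minimizer inside $\bar B$. We use its closed representative.
\begin{enumerate}
\item[(R1)] The boundary of a minimizer $E$ has measure zero. Near each boundary point with an exterior tangent ball, $E$ is the closure of a $C^2$ domain and $\cH_E=h$.
\item[(R2)] Suppose that the functions $h_k$ are uniformly bounded, and that uniformly bounded minimizers $E_k$ of $J_{h_k}$ converge to $B_1$ in $L^1$. Then, for large $k$, the boundaries $\partial E_k$ are radial graphs over $\partial B_1$. They are bounded in $C^{1,1/4}$ and converge to $\partial B_1$ in $C^1$.
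\end{enumerate}

The next lemma is our substitute for the density estimates of Caffarelli and C\'ordoba \cite{CC}. Put
\[
\chi(x)=\big(1-\dist(x,\R^N\setminus P)\big)_+ .
\]

\begin{lemma}\label{force}
Let $x_k\in\R^N$ and $R_k\to\infty$. Suppose that $\chi_k:=\chi(x_k+R_k\,\cdot)$ converges weakly-$*$ in $L^\infty(\R^N)$ to a constant $\vartheta>0$. Then $B_{R_k/2}(x_k)\subset Q$ for all large $k$.
\end{lemma}

\begin{pf}
Constants in this proof may depend on $\vartheta$, but not on $k$.

\emph{Step 1: a forced sphere.} Choose $X\in C_c^\infty(B_2;\R^N)$ with $|X|\le1$ and $X(x)=x$ on $\partial B_1$. Set
\[
h=\dv X+\max(1-|x|,-1),\qquad h_k=\vartheta^{-1}\chi_k\,(h+1)-1 .
\]
The quantity $\Per(E)-\int_E\dv X$ is nonnegative and vanishes for $E=B_1$. The function $\max(1-|x|,-1)$ is positive in $B_1$ and negative outside $\bar B_1$. Hence $B_1$ is the unique minimizer of $J_h$.

The functions $h_k$ are uniformly bounded and converge weakly-$*$ to $h$. They equal $-1$ outside $B_2$, and also wherever $\chi_k=0$. Let $E_k\subset\bar B_2$ minimize $J_{h_k}$. By compactness and lower semicontinuity of the perimeter, $E_k\to B_1$ in $L^1$, so (R2) applies. The Lipschitz constant of $h_k$ is at most $CR_k$, and therefore $\|h_k\|_{C^{0,1/4}}\le CR_k^{1/4}$. Schauder estimates for the equation $\cH_{E_k}=h_k$ now bound the principal curvatures of $\partial E_k$ by $CR_k^{1/4}$.

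Write $R=R_k$ and $E=x_k+RE_k$, and let $d$ be the signed distance to $\partial E$, positive outside. The principal curvatures of $\partial E$ are at most $CR^{-3/4}$. As the graphs $\partial E_k$ converge in $C^1$, the function $d$ is $C^2$ on $\{|d|<R^{3/4}/C\}$. On this set,
\begin{equation}\label{lapd}
\Delta d(x)=\cH_E(y)+O\big(|d(x)|R^{-3/2}\big),
\end{equation}
where $y$ is the point of $\partial E$ nearest to $x$. Moreover,
\begin{equation}\label{forced}
\cH_E\le C/R\ \text{ on }\partial E,\qquad \cH_E(y)=-1/R\ \text{ if }\chi(y)=0 .
\end{equation}

\emph{Step 2: there is no contact.} Fix $L>0$ with $g(1-L)<p+\delta\varphi^-$. Take $\eta=1/(2\Lambda R)$, so that $M=O(\log R)$, and let $t=-d-L$. For large $k$ we have $t\ge M+1$ on $B_{R/2}(x_k)$. So it is enough to prove that $G(t)\le u$.

Suppose that this fails along a subsequence, and let $\tilde u,x,i$ be given by Lemma \ref{contact}. Then $|d(x)|=O(\log R)$. Let $y$ be the point of $\partial E$ nearest to $x$. By \eqref{key} with $\tau=t$, and by \eqref{lapd},
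\[
G_i'(t(x))\Big(\frac12+R\,\cH_E(y)+o(1)\Big)\ge\frac a{4\Lambda}.
\]
In view of \eqref{forced}, this has two consequences. First, $\chi(y)>0$, so $B_1(y)\not\subset P$. Second, $G_i'(t(x))\ge1/C$. Since $G'\le g'$ for $|t|\ge1$, it follows that $t(x)$, and with it $|x-y|$, stays bounded as $k\to\infty$.

Move $y$ to the origin and pass to a subsequence. Then $d$ converges locally uniformly to a linear function $e\cdot z$ with $|e|=1$, while $G\to g$ and $\tilde u$ converges to a solution $w$. We obtain $w(z)\ge g(-e\cdot z-L)$ in $\R^N$, with equality in one component at one point. Lemma \ref{basic}(i) gives $w(z)\equiv g(-e\cdot z-L)$. In particular, $w<p+\delta\varphi^-$ on $\bar B_1$. Since $p\le u\le\tilde u$, we conclude that $B_1(y)\subset P$ for large $k$. This is a contradiction.
\end{pf}

\begin{thm}\label{T3}
Let $N$ be arbitrary, $x_k\in\Gamma$ and $R_k\to\infty$. Put $Q_k=(Q-x_k)/R_k$ and $P_k=(P-x_k)/R_k$. After passing to a subsequence, there is an open set $\Omega^+$ with the following properties, where $\Omega^-=\R^N\setminus\overline{\Omega^+}$.
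\begin{enumerate}
\item[(i)] $\Omega^+$ minimizes perimeter under compact perturbations. Every ball centered on $\partial\Omega^+$ meets both $\Omega^+$ and $\Omega^-$, and $0\in\partial\Omega^+$.
\item[(ii)] Each compact subset of $\Omega^+$ lies in $Q_k$ for large $k$, and each compact subset of $\Omega^-$ lies in $P_k$ for large $k$.
\item[(iii)] If $\partial_Nu\ge0$, then $\Omega^++se_N\subset\Omega^+$ for all $s>0$.
\end{enumerate}
\end{thm}

\begin{pf}
Pass to a subsequence along which $\min(1,\dist(\cdot,\R^N\setminus Q_k))$ converges locally uniformly, and let $\Omega^+$ be the set where the limit is positive. Define $\Omega^-$ in the same way from $P_k$; we shall see that this agrees with the definition in the statement. These sets are open and disjoint, neither contains $0$, and (ii) and (iii) hold.

\emph{Step 1: the phases do not mix.} Let $\chi^*$ be the mirror of $\chi$. We may assume that the rescalings $\chi_k$ and $\chi_k^*$ converge weakly-$*$ to functions $\chi_\infty$ and $\chi^*_\infty$.

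Let $z$ be a Lebesgue point of $\chi_\infty$ with value $\vartheta>0$. We claim that $z\in\Omega^+$. If not, there are points $z_k\notin Q_k$ with $z_k\to z$. The weak-$*$ topology is metrizable on bounded sets, so we can choose $r_j\to0$ and then $k_j\to\infty$ such that
\[
\chi_{k_j}(z+r_j\,\cdot)\overset{*}{\rightharpoonup}\vartheta,\qquad r_jR_{k_j}\to\infty,\qquad |z_{k_j}-z|<r_j/2 .
\]
Lemma \ref{force} then gives $z_{k_j}\in Q_{k_j}$ for large $j$, and the claim follows.

Since $P\cap Q=\emptyset$, we have $\chi_\infty+\chi_\infty^*\ge1$. By the claim and its mirror, $\Omega^+\cup\Omega^-$ has full measure. Also $\chi_\infty=1$ almost everywhere in $\Omega^+$. The claim therefore shows that an open ball contained in $\Omega^+$ up to a null set is contained in $\Omega^+$, and likewise for $\Omega^-$. Consequently, every ball centered outside $\Omega^+\cup\Omega^-$ meets both sets. This proves that $\Omega^-=\R^N\setminus\overline{\Omega^+}$, as well as the assertions on $\partial\Omega^+$ in (i).

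\emph{Step 2: minimality.} Fix $\rho>0$ and put $A=\Omega^+\cap B_\rho$. Let $K_j$ be compact sets increasing to $A$. Choose smooth functions $h_j\ge-1/j$ such that $h_j=j$ on $K_j$ and $h_j+1/j$ has compact support in $A$. Let $E_j\subset\bar B_\rho$ minimize $J_{h_j}$.

For fixed $j$ and large $k$, apply Proposition \ref{comp} to $x_k+R_kE_j$ with $\eta=1/(j\Lambda R_k)$. Boundary points coming from the support of $h_j+1/j$ satisfy (a), by (ii) and because $M=o(R_k)$. The other boundary points with an exterior tangent ball satisfy (b), by (R1). Thus $E_j\subset Q_k$ for large $k$. The interior of $E_j$ therefore lies in $\Omega^+$, and $E_j\subset A$ up to a null set.

If $A\subset S\subset B_\rho$, the inequality $J_{h_j}(E_j)\le J_{h_j}(S)$ now gives
\[
\Per(E_j)+j\,|K_j\setminus E_j|\le\Per(S)+|B_\rho|/j .
\]
The choice $S=B_\rho$ shows that $E_j\to A$ in $L^1$. By lower semicontinuity, $\Per(A)\le\Per(S)$ for every such $S$.

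As $\rho$ is arbitrary, $\Omega^+$ has locally finite perimeter, and no compact enlargement of $\Omega^+$ lowers its perimeter. The same holds for $\Omega^-$, which is the complement of $\Omega^+$ up to a null set. So no compact reduction of $\Omega^+$ lowers its perimeter either. For a general compact perturbation $S$, minimality follows from the inequality
\[
\Per(S\cup\Omega^+)+\Per(S\cap\Omega^+)\le\Per(S)+\Per(\Omega^+),
\]
taken in a large ball.
\end{pf}

\section{De Giorgi type results}

For $x\in\Gamma$, we say that $u$ is \emph{$\eps$-flat in $B_R(x)$ in the direction $e$}, where $|e|=1$, if
\[
B_R(x)\cap\{y:(y-x)\cdot e>\eps R\}\subset Q,\qquad B_R(x)\cap\{y:(y-x)\cdot e<-\eps R\}\subset P .
\]
Let $\omega(x,R)\le1$ be the least $\eps\ge0$ for which this holds in some direction. If $u$ is $\eps$-flat in the same ball in two directions $e\ne e'$, then
\begin{equation}\label{dir}
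|e-e'|\le4\eps .
\end{equation}
Otherwise the point $x+R(e-e')/(2|e-e'|)$ would lie in both $P$ and $Q$.

The goal of this section is the following result, valid in all dimensions.

\begin{prop}\label{flat}
If $\liminf_{R\to\infty}\omega(x_0,R)=0$ for some $x_0\in\Gamma$, then $u$ is a planar front.
\end{prop}

Its hypothesis is assumed in the next two lemmas.

\begin{lemma}\label{unif}
We have $\omega(x,R)\to0$ as $R\to\infty$, uniformly in $x\in\Gamma$.
\end{lemma}

\begin{pf}
De Giorgi's regularity theorem \cite[Chapter 8]{Gi}, with the interior estimates for minimal graphs, gives constants $\eps_0,\theta_0\in(0,1/2)$ with the following property. Let a perimeter minimizer have $0$ on its boundary, and suppose that in $B_1$ it lies between the half-spaces $\{z\cdot e>\eps\}$ and $\{z\cdot e\ge-\eps\}$, where $\eps\le\eps_0$. Then in $B_{2\theta_0}$ it lies between $\{z\cdot e'>\theta_0\eps/2\}$ and $\{z\cdot e'\ge-\theta_0\eps/2\}$ for some unit vector $e'$.

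Arguing by contradiction with Theorem \ref{T3}, we find for each $\eps\in(0,\eps_0]$ a radius $R_\eps$ such that
\[
x\in\Gamma,\quad R\ge R_\eps,\quad \omega(x,R)\le\eps\quad\Longrightarrow\quad\omega(x,\theta_0R)\le\eps .
\]
By hypothesis $\omega(x_0,R_k)\to0$ for some $R_k\to\infty$. Hence $\omega(x,R_k/2)\to0$ for each fixed $x\in\Gamma$. Iterating the implication downward from $R_k/2$ gives $\omega(x,R)\le\eps/\theta_0$ for all $R\ge R_\eps$.
\end{pf}

\begin{lemma}\label{improve}
There are $\theta,\eps_1\in(0,1)$ and $R_1>0$ such that the following holds for $x\in\Gamma$ and $R\ge R_1$. If $R^{-1/2}\le\eps\le\eps_1$ and $\omega(x,R)\le\eps$, then $\omega(x,\theta R)\le\theta^{1/2}\eps$.
\end{lemma}

\begin{pf}
We may take $x=0$, with direction of flatness $e_N$. Put $\ell=\eps R\ge R^{1/2}$. The small numbers $\theta$ and $\sigma$ are chosen at the end, and the constants $C,C_1$ do not depend on them. We take $\eps_1$ small and $R_1$ large in terms of $\sigma$. Balls in $\R^{N-1}$ are written $B'$.

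\emph{Step 1: the interface is close to a graph.} Let $y\in\Gamma\cap B_{3R/4}$ and $r=\ell/\sigma\le R/4$. Since $|y_N|\le\ell$, the solution is $2\sigma$-flat in $B_r(y)$ in the direction $e_N$. By Lemma \ref{unif}, it is also $\sigma^2$-flat there in some direction $e'$, and \eqref{dir} gives $|e'-e_N|\le8\sigma$. Thus
\[
|z_N-y_N|\le\sigma\ell+8\sigma|z-y|\qquad\text{for }z\in\Gamma\cap B_r(y).
\]
This also holds for $z\in\Gamma\cap B_{3R/4}$ with $|z-y|\ge r$, because $|z_N-y_N|\le2\ell$. Consequently,
\[
|z_N-y_N|\le17\sigma\,(\ell+|z'-y'|)\qquad\text{for all }y,z\in\Gamma\cap B_{3R/4}.
\]

The function
\[
\gamma_0(z')=\inf\{y_N+17\sigma|z'-y'|:y\in\Gamma\cap B_{3R/4}\}
\]
is $17\sigma$-Lipschitz and satisfies $z_N-17\sigma\ell\le\gamma_0(z')\le z_N$ on $\Gamma\cap B_{3R/4}$. Consider the cylinder $\mathcal C=B'_{R/2}\times(-R/2,R/2)\subset B_{3R/4}$. Each of its vertical segments runs from $P$ to $Q$, and so meets $\Gamma$. Therefore $|\gamma_0|\le2\ell$ on $B'_{R/2}$.

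Mollifying $\gamma_0$ at scale $\ell$, we obtain a smooth $\gamma$ with $|\nabla\gamma|+\ell|D^2\gamma|\le C\sigma$, and with $|\gamma|\le2\ell$ on the closure of $D=B'_{R/4}$. By connectedness along vertical segments,
\begin{equation}\label{thin}
\mathcal C\cap\{z_N>\gamma(z')+C_1\sigma\ell\}\subset Q,\qquad \mathcal C\cap\{z_N<\gamma(z')-C_1\sigma\ell\}\subset P .
\end{equation}

\emph{Step 2: graphs of constant mean curvature.} Let $\eta=R^{-3}$. For $|\lambda|\le\Lambda\eta$, consider the problem
\begin{equation}\label{cmc}
\dv\frac{\nabla f_\lambda}{\sqrt{1+|\nabla f_\lambda|^2}}=\lambda\ \text{ in }D,\qquad f_\lambda=\gamma\ \text{ on }\partial D .
\end{equation}
Comparison with the paraboloids $\pm\ell\,(3-16|z'|^2/R^2)$ gives $|f_\lambda|\le3\ell$.

To bound the gradient at a point of $\partial D$, let $s\ge0$ be the distance to the tangent hyperplane of $D$ at that point. In $D\cap\{s<20\ell\}$ we use the barriers
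\[
\gamma\pm\Big(\frac s2-\frac{s^2}{80\ell}\Big).
\]
For small $\sigma$, their gradients are at most $1$. The operator in \eqref{cmc} is at most $-1/(C\ell)$ on the upper barrier and at least $1/(C\ell)$ on the lower one. On $\{s=20\ell\}$, the upper barrier is at least $3\ell$ and the lower one is at most $-3\ell$. It follows that $|\nabla f_\lambda|\le1$ on $\partial D$. The maximum principle for the directional derivatives extends this bound to $D$.

These a priori estimates persist when $(\gamma,\lambda)$ is multiplied by a number in $[0,1]$. So \eqref{cmc} has a smooth solution \cite[Theorem 13.8]{GT}. By the gradient bound, $f_\lambda-f_0$ solves a uniformly elliptic equation in divergence form, with right side $\lambda$ and zero boundary values. The $L^\infty$ estimate for that equation, and the interior estimates for $f_0$, give
\begin{equation}\label{est}
|f_\lambda-f_0|\le C|\lambda|R^2\le\sigma\ell\ \text{ in }D,\qquad |D^2f_0|\le C\ell/R^2\ \text{ in }B'_{R/8}.
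\end{equation}

\emph{Step 3: trapping the interface.} Apply Proposition \ref{comp} to
\[
E=\big\{z:\ z'\in\bar D,\ \ f_{-\Lambda\eta}(z')+(C_1+2)\sigma\ell\le z_N\le R/4\big\}.
\]
On the open bottom face, $\cH_E=-\Lambda\eta$. For large $R$ we have $5M\le\sigma\ell$, so \eqref{thin} shows that all other boundary points satisfy (a). Hence $E\subset Q$. The mirror argument, with $f_{\Lambda\eta}$, gives the corresponding inclusion in $P$.

By \eqref{est}, the points of $D\times(-R/4,R/4)$ above the graph of $f_0+C\sigma\ell$ lie in $Q$, and those below the graph of $f_0-C\sigma\ell$ lie in $P$. Since $0\in\Gamma$, we have $|f_0(0)|\le C\sigma\ell$. For $\theta\le1/8$, Taylor's formula then gives
\[
|f_0(z')-\nabla f_0(0)\cdot z'|\le C(\sigma+\theta^2)\ell\quad\text{in }B'_{\theta R}.
\]
Therefore $\theta R\,\omega(0,\theta R)\le C(\sigma+\theta^2)\eps R$. It remains to choose $\theta$, and then $\sigma$, so that $C(\sigma+\theta^2)\le\theta^{3/2}$.
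\end{pf}

\begin{pf}[Proof of Proposition \ref{flat}]
\emph{Step 1: a common direction.} By Lemmas \ref{unif} and \ref{improve}, there is $R_2$ such that
\[
\omega(x,R)\le\theta^{1/2}\max\big\{\omega(x,R/\theta),\ (R/\theta)^{-1/2}\big\}\qquad\text{for }x\in\Gamma,\ R\ge R_2 .
\]
Iterating this inequality and using $\omega\le1$ gives $\omega(x,R)\le R^{-1/2}$.

By \eqref{dir}, the directions of flatness at two radii in $[R,2R]$ differ by at most $CR^{-1/2}$. They therefore converge as $R\to\infty$, at the rate $R^{-1/2}$. Using \eqref{dir} again in large balls, we see that the limit $e_0$ does not depend on $x$. Thus $u$ is $CR^{-1/2}$-flat in $B_R(x)$ in the direction $e_0$, for all $x\in\Gamma$ and $R\ge R_2$.

\emph{Step 2: sliding.} Fix a unit vector $e$ with $e\cdot e_0>0$. By Step 1, for every $L\ge0$ there is $s_L$ such that
\begin{equation}\label{rays}
x+se\in Q\quad\text{and}\quad x-se\in P\qquad\text{whenever }\dist(x,\Gamma)\le L\text{ and }s\ge s_L .
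\end{equation}
In particular, every line parallel to $e$ meets $\Gamma$. For $s>0$, put
\[
S_s=\{x:\ x\notin P,\ \ x+se\notin Q\}.
\]
By Lemma \ref{basic}(iii), the inequality $u\le u(\cdot+se)$ holds in $\R^N$ as soon as it holds on $S_s$.

By \eqref{rays} with $L=0$, the set $S_s$ is empty for $s\ge2s_0$. Let $s^*$ be the infimum of those $s>0$ such that $u\le u(\cdot+s'e)$ for all $s'\ge s$, and suppose that $s^*>0$. If $x\in S_s$, the segment $[x,x+se]$ meets $\Gamma$. So for $s\le s^*$, the set $S_s$ lies in $\Gamma^*=\{\dist(\cdot,\Gamma)\le s^*\}$. If all components of $u(\cdot+s^*e)-u$ had a positive lower bound on $\Gamma^*$, the bound on $\nabla u$ would allow us to decrease $s^*$. Hence there are an index $i$ and points $x_k\in\Gamma^*$ with
\[
u_i(x_k+s^*e)-u_i(x_k)\to0 .
\]

A subsequence of $u(x_k+\cdot)$ converges to a solution $w$ with $w(\cdot+s^*e)\ge w$ and $w_i(s^*e)=w_i(0)$. By Lemma \ref{basic}(i), $w_i$ is periodic in the direction $e$. On the other hand, \eqref{rays} gives $w(se)\in\cQ$ and $w(-se)\in\cP$ for all large $s$. This contradicts $p+\delta\varphi^-<q-\delta\varphi^+$, so $s^*=0$.

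\emph{Step 3: conclusion.} We have shown that $\partial_eu\ge0$ whenever $e\cdot e_0>0$. By continuity, $\partial_eu=0$ for $e\perp e_0$. Thus $u=\tilde g(e_0\cdot x)$ with $\tilde g$ nondecreasing. By \eqref{rays}, Lemma \ref{basic}(ii) and its mirror, $\tilde g(-\infty)=p$ and $\tilde g(+\infty)=q$.

Lemma \ref{basic}(iii) gives $\tilde g(\cdot+s)\ge g$ for large $s$, and there is a least such $s$ because $\tilde g(-\infty)=p<g$. For nearby shifts, the set where $g\notin\cP$ and $\tilde g(\cdot+s)\notin\cQ$ stays in a fixed compact interval. Lemma \ref{basic}(iii) therefore forces contact at the least $s$, and Lemma \ref{basic}(i) gives $\tilde g(\cdot+s)=g$.
\end{pf}

We can now prove the results stated in the introduction.

\begin{pf}[Proof of Theorems \ref{T1} and \ref{T2}]
We know from Corollary \ref{czero} that $c=0$. Apply Theorem \ref{T3} with a fixed center $x_0\in\Gamma$ and any $R_k\to\infty$. If $\Omega^+$ is a half-space, part (ii) of that theorem gives $\omega(x_0,R_k)\to0$ along the subsequence, and Proposition \ref{flat} finishes the proof. We check that $\Omega^+$ is a half-space in each case.

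(i) For $N\le7$, every nontrivial entire perimeter minimizer is a half-space, by Simons' theorem \cite[Chapter 17]{Gi}.

(ii) For $N=8$ we recall the classical argument for monotone minimizers. A tangent cone $K$ of $\Omega^+$ at infinity is minimizing and satisfies $K+se_8\subset K$ for $s>0$. Its boundary is smooth away from the origin \cite[Chapter 11]{Gi}. Its link is a closed embedded minimal hypersurface of the sphere, and is therefore connected. On the link, the vertical component $\nu_8\ge0$ of the inner normal satisfies $\Delta\nu_8+|\mathrm{II}|^2\nu_8=0$, where $\mathrm{II}$ is the second fundamental form.

If $\nu_8\not\equiv0$, then $\nu_8>0$, and integrating the equation gives $\mathrm{II}\equiv0$. If $\nu_8\equiv0$, then $K$ is invariant under vertical translations, so the origin cannot be an isolated singularity. In both cases $K$ is a half-space. By the monotonicity formula, so is $\Omega^+$.

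(iii) Choose $\delta$ so small that $p_1+\delta\varphi_1^-<\mu<q_1-\delta\varphi_1^+$. The region above $\{|x_N|\le C(1+|x'|)\}$ is then disjoint from $P$, and the region below it is disjoint from $Q$. Hence $\Omega^+$ contains $\{x_N>C|x'|\}$ and $\Omega^-$ contains $\{x_N<-C|x'|\}$. By Theorem \ref{T3}(iii), $\Omega^+$ agrees almost everywhere with the region above the graph of a locally bounded function of at most linear growth. By minimality, this function is a smooth entire solution of the minimal surface equation \cite[Chapter 14]{Gi}. Such a solution with at most linear growth is affine \cite[Chapter 17]{Gi}.

This proves Theorem \ref{T2}, and hence Theorem \ref{T1}.
\end{pf}

\begin{pf}[Proof of Corollary \ref{CLV}]
Put $u=(U,-V)$, $p=(0,-1)$ and $q=(1,0)$. Then $u$ solves \eqref{main} with
\[
F_1(w)=-w_1(1-w_1+k_1w_2),\qquad F_2(w)=-\frac rd\,w_2(1+w_2-k_2w_1).
\]
The derivatives $\partial_2F_1=-k_1w_1$ and $\partial_1F_2=(r/d)k_2w_2$ are nonpositive in $[p,q]$ and negative in its interior. The matrices $DF(p)$ and $DF(q)$ are triangular, with diagonals $(k_1-1,\ r/d)$ and $(1,\ r(k_2-1)/d)$. This gives (A1) and (A2).

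For $k_1,k_2>1$ and $d,r>0$, the parabolic Lotka--Volterra system has a strictly monotone travelling front joining $(0,1)$ to $(1,0)$ \cite{Ga,Ka}. This gives (A3) with $(b_1,b_2)=(1,1/d)$. The front takes values in the interior of $[p,q]$, so (A4) holds too. Theorem \ref{T1} now applies.
\end{pf}

\begin{rem}
Condition \eqref{lim} can be weakened in the spirit of Farina and Valdinoci \cite{FV}. Suppose that $\partial_Nu\ge0$, that the limit of $u$ as $x_N\to+\infty$ is $q$ or a planar front, and that its limit as $x_N\to-\infty$ is $p$ or a planar front. Continuing the family of vertical translates of $u$ by translates of those fronts shows that $u$ is embedded. By Theorem \ref{T2}, $u$ is a planar front if $N\le8$.
\end{rem}

\begin{rem}
We have not removed the hypothesis on the limits altogether. For the scalar equation, this is done by classifying stable solutions in one dimension less \cite{AC,CFFFS,LLWWWW,OA}, using the second variation of the energy. We do not know whether the limits can be dropped for nongradient systems, even when $N=2$. Our proof also relies on (A2), which keeps the width $M$ of the barriers logarithmic in $\eta$. Degenerate stable states are not covered.
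\end{rem}

\end{document}
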